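\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newenvironment{named}[1]{\par\medskip\noindent\textbf{#1.}\ \slshape}{\par\medskip}
\newcommand{\otp}{\operatorname{otp}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\rest}{\mathbin{\upharpoonright}}

\title{One Cohen Real Can Make Lindel\"of Spaces\\
with Points $G_\delta$ Arbitrarily Large}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent After a Cohen real is added to a model of global square, there are
zero-dimensional Hausdorff Lindel\"of spaces with points $G_\delta$ of
arbitrarily large size below the least weakly Mahlo cardinal. It is therefore
consistent with ZFC and GCH that such spaces exist in every infinite
cardinality, and ZFC proves no bound on their size. The spaces have Lindel\"of
countable powers, and they stay Lindel\"of after countably closed forcing.
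\end{abstract}

Arhangel'skii \cite{A} proved in 1969 that a first countable Hausdorff
Lindel\"of space has at most continuum many points, and he asked what happens
if one assumes only that every point is a $G_\delta$ set. He showed that such a
space is smaller than any measurable cardinal, and Juh\'asz \cite{Ju} showed
that for $T_1$ spaces there is no better bound. But Juh\'asz's spaces are not
Hausdorff, and this has left the following problem (see \cite{T} for its
history). Does ZFC prove some bound on the size of a Hausdorff, or at least of
a regular, Lindel\"of space with points $G_\delta$? We show that it does not.
A single Cohen real, added to a suitable ground model, produces such spaces of
every infinite size.

A few definitions are needed for the statement. From now on a \emph{space} is
Hausdorff and has a base of clopen sets, so it is regular. \emph{Global square}
asserts that to each singular limit ordinal $\alpha$ one can assign a club
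$C_\alpha\subseteq\alpha$ with $\otp(C_\alpha)<\alpha$, in such a way that
every limit point $\beta<\alpha$ of $C_\alpha$ is singular and satisfies
$C_\beta=C_\alpha\cap\beta$. Jensen \cite{Je} proved that this holds in $L$. An
uncountable regular cardinal is \emph{weakly Mahlo} if the regular cardinals
below it form a stationary set. In a forcing extension, an old space carries
the topology generated by its old open sets.

\begin{named}{Main Theorem}
Suppose that global square holds in $V$, that $c$ is a Cohen real over $V$, and
that $\kappa$ is a cardinal with no weakly Mahlo cardinal at or below it. Then
in $V[c]$ there is a Lindel\"of space $X$ with points $G_\delta$ and
$|X|\geq\kappa$. Indeed, $X^\omega$ is Lindel\"of, and it remains so after any
further countably closed forcing.
\end{named}

We will deduce that if ZFC is consistent, then so is ZFC $+$ GCH $+$ ``every
infinite cardinal is the size of a Lindel\"of space with points $G_\delta$''.

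The first regular example larger than the continuum was forced by Shelah
\cite{S}, and has size $\aleph_2$. Gorelic \cite{G} forced one of size
$2^{\aleph_1}$ together with CH, and Dow \cite{D} built one of that size from
$\diamondsuit^*$. The closest result to ours is due to Usuba \cite{U}: any
c.c.c.\ forcing which adds a real creates an example of size at least
$(2^{\aleph_1})^V$. The largest example known to us, measured in the beth
hierarchy, is that of Knight \cite{K}, who used flat morasses to reach
$\aleph_\omega$ under GCH. None of these results goes beyond $\beth_\omega$.

Our method comes from the Key Lemma of Hamkins \cite{H}. A sequence is
\emph{fresh} if it is not in $V$ but all its proper initial segments are.
Hamkins proved that nontrivial forcing of size $\beta$, followed by
${\leq}\beta$-closed forcing, adds no fresh subset to an ordinal of cofinality
above $\beta$. His proof lets the new small set choose a path through a ground
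model tree of attempts. The outcome cannot be in $V$, since it would reveal the
path. We use both the lemma and its proof. By the lemma, the fresh branches of
a ground model tree have countable cofinality, which makes them $G_\delta$
points. By the idea of the proof, a limiting process which never stabilizes can
be steered to a fresh branch, and this gives the Lindel\"of property.

We also borrow from Dow and Usuba the device of replacing a troublesome point
by a whole space, in the manner of Fedorchuk's resolutions. Usuba has already
applied square sequences to this problem, at $\omega_2$. The new ingredients
here are a strong form of the Lindel\"of property which survives countable
products, and the use of a countable power to get past a regular cardinal.

\bigskip

We turn to the proof, working in $V[c]$ until the last theorem. Cofinalities
are the same as in $V$. A fresh sequence of natural numbers has limit length,
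and this length has cofinality $\omega$, for otherwise a single initial segment
of $c$ would decide cofinally many of its initial segments.

Let $I$ be a proper $\sigma$-ideal on a set $\Omega$. Subsets of $\Omega$ not
in $I$ are \emph{positive}, and ``almost everywhere'' refers to $I$. A positive
set $A$ \emph{decides} $E\subseteq\Omega$ if one of $A\cap E$ and
$A\setminus E$ is in $I$. A \emph{run} is a descending sequence
$A_0\supseteq A_1\supseteq\cdots$ of positive sets. Given a run, call $E$
\emph{large} if $A_n\setminus E\in I$ for some $n$. The large sets form a
filter disjoint from $I$. A map from $\Omega$ into a space \emph{converges} to
a point $x$ along the run if every neighborhood of $x$ has large preimage.

Let $\chi$ be a large regular cardinal. A countable $N\prec H_\chi$ containing
$\Omega$ and $I$ is \emph{suitable} if $K\cap N\in V$ for every $K\in N\cap V$.
Every element of $H_\chi$ belongs to a suitable model. For if $N_0\in V$ is a
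countable elementary submodel of $H_\chi^V$ containing the relevant names, then
$N_0[c]\prec H_\chi$ and $N_0[c]\cap V=N_0$. A run is \emph{fresh for $N$} if
its terms lie in $N$ and the following hold.
\begin{enumerate}
\item[(F1)] Every family in $N$ which is dense and open among the positive
sets, ordered by inclusion, contains some $A_n$.
\item[(F2)] If $\langle E_v\mid v\in K\rangle\in N$ is a family of subsets of
$\Omega$ and $K\in V$, then either a single $A_n$ decides all the $E_v$, or
else $\{v\in K\cap N\mid E_v\text{ is large}\}\notin V$.
\end{enumerate}

\begin{named}{Key Lemma}
For every suitable $N$ there is a run which is fresh for $N$.
\end{named}

\begin{proof}
Call a subset of $2^\omega$ \emph{negligible} if every perfect set has a
perfect subset disjoint from it. Marczewski \cite{M} proved that a countable
union of negligible sets is negligible. The following claim is where the Cohen
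real chooses a path. It is a relative of the theorem of Groszek and Slaman
\cite{GS} that perfect sets contain new reals.

\begin{named}{Claim}
The set $2^\omega\cap V$ is negligible.
\end{named}

Let $P$ be perfect, and let $\dot P$ be a name for $P$ which is forced to be
closed. For each finite initial segment $q$ of $c$, the set
$F_q=\{y\in2^\omega\cap V\mid q\Vdash\check y\in\dot P\}$ is a closed set of
$V$, and $P\cap V$ is the union of these sets. If they are all countable, then
$P\cap V$ is countable and is avoided by a perfect subset of $P$. Otherwise $V$
has a continuous injection $e$ of $2^\omega$ into some $F_q$. Reinterpreted in
$V[c]$, the map $e$ still has range inside $P$, because $P$ is closed and the
old reals are dense. Write $c\oplus r$ for the real which interleaves $c$ and
$r$. The perfect set $\{e(c\oplus r)\mid r\in2^\omega\}$ misses $V$, since $c$
can be decoded from $e$ and any one of its members. This proves the claim.

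Now list the dense open families in $N$ as $D_m$, and the families mentioned in
(F2) as $\langle E^m_v\mid v\in K_m\rangle$, for $m<\omega$. Say that a
positive set is \emph{$m$-decisive} if it decides every $E^m_v$, and
\emph{$m$-indecisive} if none of its positive subsets is $m$-decisive. Both
properties pass to positive subsets, and every positive set has a positive
subset with one of them. We choose positive sets $A_s\in N$ for
$s\in2^{<\omega}$, descending along branches, so that for all $m<n$ and all
distinct $s,s'\in2^n$:
\begin{enumerate}
\item $A_s\in D_m$, and $A_s$ is either $m$-decisive or $m$-indecisive;
\item $A_s$ decides $E^m_v$ for the first $n$ elements $v$ in a fixed
enumeration of $K_m\cap N$;
\item if $A_s$ and $A_{s'}$ are both $m$-indecisive, then they decide some
$E^m_v$ with $v\in K_m\cap N$ in opposite ways.
\end{enumerate}
Each level requires finitely many shrinkings, all possible in $N$. Arrange 1
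and 2 first. For an instance of 3, use elementarity to find $v\in K_m\cap N$
such that $A_s$ does not decide $E^m_v$. Shrink $A_{s'}$ to decide this set,
and then shrink $A_s$ to decide it the other way.

Each $r\in2^\omega$ gives a run $\langle A_{r\rest n}\mid n<\omega\rangle$
satisfying (F1). Let $O_m$ be the clopen set of $r$ for which
$A_{r\rest(m+1)}$ is $m$-indecisive. If $r\notin O_m$, then the run satisfies
(F2) for the $m$th family. For $r\in O_m$ put
\[
\varphi_m(r)=\{v\in K_m\cap N\mid E^m_v\text{ is large along the run of }r\}.
\]
By 2 and 3, this is a continuous injection of $O_m$ into the power set of
$K_m\cap N$, which is a countable set of $V$. So $\varphi_m$ carries perfect
sets homeomorphically to perfect sets, and by the claim
$\{r\in O_m\mid\varphi_m(r)\in V\}$ is negligible. Some $r$ avoids all of these
countably many negligible sets, and its run is fresh for $N$.
\end{proof}

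Let us say that a statement holds for \emph{typical} runs if, for every
sufficiently large regular $\chi$, there is $a\in H_\chi$ such that it holds
whenever $N\prec H_\chi$ is suitable, $a\in N$, and the run is fresh for $N$. A
space $X$ is \emph{tame} if, for all $\Omega$ and $I$, every map
$f:\Omega\to X$ converges along typical runs.

When checking tameness we may put into $N$ any set fixed in advance. So we
always assume that $N$ contains $f$ and the data from which the space was
built. We will also use the following observation.
\begin{enumerate}
\item[$(*)$] If $\langle f_j\mid j\in J\rangle$ is a family of maps from
$\Omega$ into tame spaces, then along a typical run $f_j$ converges for every
$j\in J\cap N$.
\end{enumerate}
To see this, put into $N$ a function which selects a parameter $a_j$ for each
$f_j$.

Ordinals will always carry the following topology. A point $\alpha$ of
uncountable cofinality has the basic neighborhoods $(\beta,\alpha]$ for
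$\beta<\alpha$, and all other points are isolated.

\begin{named}{Tameness Lemma}
Tame spaces are Lindel\"of. Closed subspaces and countable products of tame
spaces are tame. Every successor ordinal is tame, and the limit of a map into
it along a typical run belongs to $N$.
\end{named}

\begin{proof}
Suppose that an open cover of a tame space $X$ has no countable subcover. Then
it generates a proper $\sigma$-ideal $I$ on $\Omega=X$. By tameness and the Key
Lemma, the identity map converges along some run. A member of the cover
containing the limit is both large and in $I$, which is impossible. The
assertion about closed subspaces is clear, and the one about products follows
from $(*)$ with $J=\omega$.

Let $f:\Omega\to\gamma+1$. Given a positive $A$, let $\alpha$ be least such
that $B=\{z\in A\mid f(z)\leq\alpha\}$ is positive. For each $\beta<\alpha$ we
have $\beta<f\leq\alpha$ almost everywhere on $B$. If $\alpha$ is isolated,
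then $f=\alpha$ almost everywhere on $B$, since $I$ is a $\sigma$-ideal. In
either case, each neighborhood of $\alpha$ contains the values of $f$ almost
everywhere on $B$. The positive sets $B$ which admit such an $\alpha$ therefore
form a dense open family. By (F1) some $A_n$ is one of them. Its $\alpha$ is
the limit of $f$, and lies in $N$ by elementarity.
\end{proof}

A \emph{space over} an ordinal $\theta$ is a space $S$ with a continuous
surjection $\pi:S\to\theta$ such that, for each $\alpha<\theta$, the subspace
$\pi^{-1}[0,\alpha]$ is tame and the fiber $\pi^{-1}(\alpha)$ has points
$G_\delta$ in its relative topology. It \emph{resolves} $\alpha$ if the points
of this fiber are $G_\delta$ in $S$. Isolated ordinals are always resolved. A
\emph{spine} over $\theta$ is a space over $\theta$ which resolves every
$\alpha<\theta$. Thus a spine over $\kappa+1$ is a tame space with points
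$G_\delta$ and size at least $\kappa$, and our aim is to build one. The next
lemma copies the fibers of a space over $\theta$ into another space.

\begin{named}{Resolution Lemma}
Let $\pi:S\to\theta$ be a space over $\theta$, let $Y$ be a space, and let
$R\subseteq Y$. For each $y\in R$ let $h_y$ be a continuous map from $Y$ into
an interval $[0,\alpha]$ with $\alpha<\theta$, and let $K_y$ be a set with
$y\in K_y\subseteq R$. Assume, for all $y\in R$ and $x\in Y$:
\begin{enumerate}
\item[(a)] if $x\in K_y$, then $x$ has a neighborhood $U$ with
$h_y\rest U=h_x\rest U$ and $K_y\cap U=K_x\cap U$;
\item[(b)] if $x\notin K_y$, then $x$ has a neighborhood which misses $K_y$ and
on which $h_y$ is constant.
\end{enumerate}
Then there are a space $X$ and a continuous surjection $p:X\to Y$ with the
following properties.
\begin{enumerate}
\item Every fiber of $p$ has points $G_\delta$, and the fibers over
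$Y\setminus R$ are singletons.
\item If $y\in R$, if $S$ resolves $\alpha=h_y(y)$, and if $\{y\}$ is
relatively $G_\delta$ in $h_y^{-1}(\alpha)$, then the points of $p^{-1}(y)$ are
$G_\delta$ in $X$.
\item Let $f:\Omega\to X$. Along a typical run, if $p\circ f$ converges to a
point which is in $N$ or outside $R$, then $f$ converges.
\end{enumerate}
\end{named}

\begin{proof}
Let $X$ be the disjoint union of $Y\setminus R$ and
$\{(y,s)\in R\times S\mid\pi(s)=h_y(y)\}$, and let $p$ be the projection to
$Y$. Choose a point $\sigma(\alpha)\in\pi^{-1}(\alpha)$ for each
$\alpha<\theta$. For $y\in R$ define $g_y:X\to S$ by
\[
g_y(w)=\begin{cases}
s&\text{if }w=(x,s)\text{ and }x\in K_y,\\
\sigma(h_y(p(w)))&\text{if }p(w)\notin K_y.
\end{cases}
\]
By (a) we have $h_y(x)=h_x(x)$ for $x\in K_y$, so $\pi\circ g_y=h_y\circ p$.
Give $X$ the weakest topology making $p$ and all the $g_y$ continuous. These
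maps separate points, so $X$ is Hausdorff and has a clopen base.

Property 1 holds because $g_y$ maps $p^{-1}(y)$ continuously and injectively
into a fiber of $S$. For property 2, take a $G_\delta$ set $G\subseteq Y$ with
$G\cap h_y^{-1}(\alpha)=\{y\}$. Then $\{(y,s)\}=g_y^{-1}(s)\cap p^{-1}(G)$,
which is a $G_\delta$ set.

For property 3, let $x$ be the limit of $p\circ f$. If $x\notin R$, then by (b)
each $g_y$ is constant over a neighborhood of $x$, so $f$ converges to the one
point over $x$. Suppose that $x\in R\cap N$. Each map $g_y\circ f$ takes its
values in a tame subspace of $S$, so by $(*)$ the map $g_x\circ f$ converges to
some $s$. By continuity $\pi(s)=h_x(x)$, and so $(x,s)\in X$. By (a) and (b),
each $g_y$ is either equal to $g_x$ or constant over some neighborhood of $x$.
In both cases $g_y\circ f$ converges to $g_y(x,s)$. Hence $f$ converges to
$(x,s)$.
\end{proof}

We apply this first to trees. Let $T\in V$ be a nonempty set of transfinite
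sequences of natural numbers, closed under initial segments. Call $T$
\emph{complete} if it contains every sequence in $V$ of limit length whose
proper initial segments all lie in $T$. Let $Y_T$ consist of $T$ together with
the fresh sequences whose proper initial segments all lie in $T$. Write $|t|$
for the length of $t$. For $t\in T$ and $x\in Y_T$, let $h_t(x)$ be the length
of the longest common initial segment of $t$ and $x$. Give $Y_T$ the weakest
topology making every $h_t:Y_T\to|t|+1$ continuous. The cone
\[
[t]=\{x\in Y_T\mid t\subseteq x\}=h_t^{-1}(|t|)
\]
is clopen when $t$ has successor length. These cones separate points, so $Y_T$
is a space.

\begin{named}{Tree Lemma}
Suppose that $T\in V$ is complete, that its members have length less than
$\theta$, and that there is a spine over $\theta$. Then $Y_T$ is a continuous
image of a tame space with points $G_\delta$.
\end{named}

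\begin{proof}
We use the Resolution Lemma with $Y=Y_T$, $R=T$ and
$K_t=\{x\mid x\subseteq t\}$. Condition (a) is trivial for $x=t$, and for
$x\subsetneq t$ it is witnessed by the complement of $[t\rest(|x|+1)]$. If
$x\not\subseteq t$, then $[x\rest(h_t(x)+1)]$ witnesses (b). Let $p:X\to Y_T$
be the resulting map.

For $t\in T$, the set $\{t\}$ is obtained from $[t]$ by removing the countably
many clopen cones above the immediate successors of $t$. So the points over $t$
are $G_\delta$, by property 2. A fresh $b\in Y_T$ has no proper extension in
$Y_T$, and its length has cofinality $\omega$. So $\{b\}$ is an intersection of
countably many clopen cones, and the one point over $b$ is $G_\delta$ as well.

By property 3, tameness will follow once we show that every $f:\Omega\to Y_T$
converges along a typical run, to a point which is in $N$ or is fresh. Let $K$
be the set of members of $T$ of successor length, and apply (F2) to the sets
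$E_t=f^{-1}[t]$ for $t\in K$.

Suppose first that some $A_n$ decides all the $E_t$. Those $t\in K$ for which
$t\subseteq f$ almost everywhere on $A_n$ form a chain. Let $x$ be its union.
Then $x\in N$, and $x\in Y_T$ because $T$ is complete. For $t\in K$, the
statement $t\subseteq f$ holds almost everywhere on $A_n$ if $t\subseteq x$,
and it fails almost everywhere on $A_n$ otherwise. Now fix any $t\in T$ and let
$\alpha=h_t(x)$. Applying this to the initial segments of $t$, we see that
$h_t\circ f\leq\alpha$ almost everywhere on $A_n$, and that for each
$\beta<\alpha$ we have $h_t\circ f>\beta$ almost everywhere on $A_n$. If
$\alpha$ is isolated, it follows that $h_t\circ f=\alpha$ almost everywhere on
$A_n$. Thus $h_t\circ f$ converges to $h_t(x)$ for every $t$, and $f$ converges
to $x$.

Otherwise the chain $Z=\{t\in K\cap N\mid E_t\text{ is large}\}$ is not in $V$.
Let $b$ be its union. Since $Z=\{t\in K\cap N\mid t\subseteq b\}$ and
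$K\cap N\in V$, the sequence $b$ is not in $V$. Its proper initial segments are
in $T$, so it is a fresh member of $Y_T$. As we saw in checking (b), each $h_t$
is constant on a cone $[b\rest(\beta+1)]$. This cone contains $[t']$ for some
$t'\in Z$, so its preimage under $f$ is large. Hence $f$ converges to $b$.
\end{proof}

The trees we need come from subadditive colorings. The next lemma is known, and
its substance is a theorem of Lambie-Hanson and L\"ucke \cite{LL}.

\begin{named}{Coloring Lemma}
Assume global square, and let $\lambda$ be an uncountable regular cardinal
which is not weakly Mahlo. Then there is $d:[\lambda]^2\to\omega$ which is
unbounded on $[A]^2$ for every unbounded $A\subseteq\lambda$, and which
satisfies, for all $\gamma<\beta<\alpha<\lambda$,
\[
d(\gamma,\alpha)\leq\max\{d(\gamma,\beta),d(\beta,\alpha)\}
\quad\text{and}\quad
d(\gamma,\beta)\leq\max\{d(\gamma,\alpha),d(\beta,\alpha)\}.
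\]
\end{named}

\begin{proof}
Recall that $\square(\lambda)$ asserts that there are clubs
$D_\alpha\subseteq\alpha$, for limit $\alpha<\lambda$, such that
$D_\beta=D_\alpha\cap\beta$ whenever $\beta$ is a limit point of $D_\alpha$,
but no club $D\subseteq\lambda$ satisfies $D\cap\alpha=D_\alpha$ at all its
limit points. To verify this, fix a club $E\subseteq\lambda$ of singular limit
ordinals. For a limit point $\alpha<\lambda$ of $E$, let
$D_\alpha=C_\alpha\cap E$ if this set is unbounded in $\alpha$. Otherwise
$\cf(\alpha)=\omega$, and we let $D_\alpha\subseteq E$ be cofinal in $\alpha$
of order type $\omega$. These clubs cohere, and $\otp(D_\alpha)<\alpha$,
whereas any club $D\subseteq\lambda$ has a limit point $\alpha$ with
$\otp(D\cap\alpha)=\alpha$. Identifying $E$ with $\lambda$ gives
$\square(\lambda)$.

By \cite{LL}, the principle $\square(\lambda)$ implies
$\square^{\mathrm{ind}}(\lambda,\omega)$. This says that for limit
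$\alpha<\lambda$ there are $i(\alpha)<\omega$ and clubs
$C^i_\alpha\subseteq\alpha$ for $i(\alpha)\leq i<\omega$, increasing with $i$,
such that:
\begin{enumerate}
\item if $\beta<\alpha$ is a limit point of $C^i_\alpha$, then $i(\beta)\leq i$
and $C^i_\beta=C^i_\alpha\cap\beta$;
\item every limit $\beta<\alpha$ is a limit point of some $C^i_\alpha$;
\item there is no club $D\subseteq\lambda$ such that, at each of its limit
points $\alpha$, the set $D\cap\alpha$ is one of the $C^i_\alpha$.
\end{enumerate}
For limit ordinals $\beta<\alpha$, let $d(\beta,\alpha)$ be the least $i$ as in
2. Both inequalities follow from 1. If $d\leq m$ on $[A]^2$ for an unbounded
$A$, then the clubs $C^m_\alpha$ for $\alpha\in A\setminus\{\min A\}$
end-extend one another, and their union violates 3. Finally, identify the limit
ordinals below $\lambda$ with $\lambda$.
\end{proof}

The construction of spines has three parts. The first is the central one, since
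it puts a top on a spine of regular length.

\begin{named}{Spine Theorem I}
Let $\lambda$ be an uncountable regular cardinal which carries, in $V$, a
coloring $d$ as in the Coloring Lemma. If there is a spine over $\lambda$, then
there is a spine over $\lambda+1$.
\end{named}

\begin{proof}
In $V$, let $T$ be the set of all $t\in\omega^{<\lambda}$ such that
\[
d(\gamma,\beta)\leq\max\{t(\gamma),t(\beta)\}
\quad\text{whenever }\gamma<\beta<|t|.
\]
No sequence in $V$ of length $\lambda$ satisfies this condition, for it would
be constant on an unbounded set, and $d$ would be bounded there. So $T$ is
complete. By the Tree Lemma there are a tame space $X$ with points $G_\delta$
and a continuous surjection $p:X\to Y_T$.

For $\alpha<\lambda$ and $k<\omega$, define $t_{\alpha,k}:\alpha\to\omega$ by
$t_{\alpha,k}(\gamma)=\max\{d(\gamma,\alpha),k\}$. The second inequality for
$d$ shows that $t_{\alpha,k}\in T$, and the two together show that
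\[
t_{\beta,k}=t_{\alpha,k}\rest\beta
\quad\text{whenever }\beta<\alpha\text{ and }k\geq d(\beta,\alpha).
\tag{$\dagger$}
\]
Let $S$ be the subspace of $(\lambda+1)\times X^\omega$ consisting of the pairs
$(\alpha,x)$ such that either $\alpha=\lambda$, or else $\alpha<\lambda$ and
$p(x_k)=t_{\alpha,k}$ for all but finitely many $k$. The first projection maps
$S$ continuously onto $\lambda+1$.

Each $x\in X^\omega$ is a $G_\delta$ point of $X^\omega$. Since $t_{\alpha,k}$
has length $\alpha$, there is at most one $\alpha<\lambda$ with
$(\alpha,x)\in S$. So every point of $S$ lies in a $G_\delta$ subset of $S$
with at most two elements, and is therefore $G_\delta$.

It remains to show that $S$ is tame. Let $f:\Omega\to S$ have coordinates
$e:\Omega\to\lambda+1$ and $f_k:\Omega\to X$. By the Tameness Lemma, along a
typical run $f$ converges in $(\lambda+1)\times X^\omega$ to some $(\alpha,x)$
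with $\alpha\in N$. We must show that $(\alpha,x)\in S$, and we may assume that
$\alpha<\lambda$. Then $\{z\mid e(z)\leq\alpha\}$ is large. For $z$ in this
set, the definition of $S$ and $(\dagger)$ give a least $m(z)<\omega$ such that
\[
p(f_k(z))=t_{\alpha,k}\rest e(z)\quad\text{for all }k\geq m(z).
\]
Put $m(z)=\omega$ elsewhere. The function $m$ belongs to $N$. Because $I$ is a
$\sigma$-ideal, the positive sets on which $m$ is constant are dense, so by
(F1) it has a constant value $m_0$ on a large set. This value is finite.

Fix $k\geq m_0$ and write $t=t_{\alpha,k}$. On a large set, $p\circ f_k$ takes
its values in $\{y\mid y\subseteq t\}$ and $h_t\circ p\circ f_k=e$. The set
$\{y\mid y\subseteq t\}$ is closed in $Y_T$, by condition (b) in the proof of
the Tree Lemma. Passing to the limit, we get $p(x_k)\subseteq t$ and
$h_t(p(x_k))=\alpha$. So $p(x_k)=t_{\alpha,k}$ for all $k\geq m_0$, as
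required.
\end{proof}

The second part shows that singular ordinals take care of themselves.

\begin{named}{Spine Theorem II}
Assume global square. If some space over $\theta$ resolves every uncountable
regular cardinal below $\theta$, then there is a spine over $\theta$.
\end{named}

\begin{proof}
Given any space $S$ over $\theta$, we apply the Resolution Lemma with
$Y=\theta$, taking for $R$ the set of singular limit ordinals below $\theta$.
For $\alpha\in R$, let $K_\alpha$ consist of $\alpha$ and the limit points of
$C_\alpha$. Let $h_\alpha(\beta)=\otp(C_\alpha\cap\beta)$ for
$\beta\leq\alpha$, and $h_\alpha(\beta)=0$ for $\beta>\alpha$.

If $\beta\in K_\alpha$, then $C_\beta=C_\alpha\cap\beta$, so $[0,\beta]$
witnesses (a). If $\beta\notin K_\alpha$, then (b) is witnessed by $\{\beta\}$
when $\beta$ is isolated, by $(\alpha,\beta]$ when $\beta>\alpha$, and by
$(\sup(C_\alpha\cap\beta),\beta]$ otherwise. In particular $h_\alpha$ is
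continuous off $K_\alpha$. At a point $\beta\in K_\alpha$ of uncountable
cofinality it is continuous because it is monotone on $[0,\beta]$ and
$h_\alpha(\beta)$, which also has uncountable cofinality, is the supremum of
the earlier values. Note also that $\alpha$ is the only point at which
$h_\alpha$ takes the value $\otp(C_\alpha)$.

Call the resulting space $S'$. By properties 1 and 3 and the Tameness Lemma, it
is a space over $\theta$. By property 2, it resolves $\alpha\in R$ whenever $S$
resolves $\otp(C_\alpha)$.

Let $S_0$ be the space in the hypothesis and let $S_{n+1}=S_n'$. Every ordinal
outside $R$ is resolved by $S_0$. Since $\otp(C_\alpha)<\alpha$ for
$\alpha\in R$, induction on $\alpha$ shows that every $\alpha<\theta$ is
resolved by some $S_n$. Let $S_\omega\subseteq\prod_nS_n$ consist of the
sequences whose coordinates all lie over the same ordinal. Its part over
$[0,\alpha]$ is closed in a countable product of tame spaces, and its fibers
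are countable products of spaces with points $G_\delta$. So it is a space over
$\theta$.

Suppose that $x\in S_\omega$ lies over $\alpha$, and that $S_n$ resolves
$\alpha$. Then $\{x'\in S_\omega\mid x'_n=x_n\}$ is a $G_\delta$ set contained
in the fiber over $\alpha$. Since $\{x\}$ is relatively $G_\delta$ in that
fiber, it is $G_\delta$ in $S_\omega$.
\end{proof}

\begin{named}{Spine Theorem III}
Assume that global square holds in $V$. If $\lambda$ is an ordinal with no
weakly Mahlo cardinal at or below it, then in $V[c]$ there is a spine over
$\lambda+1$.
\end{named}

\begin{proof}
The global square sequence of $V$ is still one in $V[c]$. We use induction on
$\lambda$. For $\lambda=0$ take one point, and at a successor adjoin an
isolated point.

Let $\lambda$ be a limit ordinal. Choose a club $E\subseteq\lambda$ with
$0\in E$ such that no uncountable regular cardinal below $\lambda$ is a limit
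point of $E$. If $\lambda$ is singular, add $0$ to a club of order type
$\cf(\lambda)$ lying above $\cf(\lambda)$. If $\lambda=\omega$, take
$E=\omega$. Otherwise use the fact that $\lambda$ is not weakly Mahlo.

For consecutive elements $\gamma<\gamma'$ of $E$, take a spine over
$\gamma'+1$, and let $B_\gamma$ be its part over $(\gamma,\gamma']$. This is a
tame space with points $G_\delta$. Let $S$ be the disjoint union of the
$B_\gamma$, together with a single point over each remaining ordinal of
$\lambda+1$, and let $\pi:S\to\lambda+1$ be the projection. Give $S$ the
topology generated by the open subsets of the $B_\gamma$ and the preimages of
open sets under $\pi$. Each $B_\gamma$ is then a clopen subspace of $S$.

To see that $S$ is tame, let $f:\Omega\to S$. Along a typical run, $\pi\circ f$
converges to some $\alpha\in N$. If $\alpha$ lies in none of the intervals
$(\gamma,\gamma']$, then $f$ converges to the single point over $\alpha$. If
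$\alpha\in(\gamma,\gamma']$, then $\gamma\in N$ and $f^{-1}(B_\gamma)$ is
large. Let $f_\gamma:\Omega\to B_\gamma$ agree with $f$ on this set and be
constant elsewhere. These maps can be fixed in advance for all $\gamma$, so
$f_\gamma$ converges by $(*)$, and hence so does $f$.

Thus $S$ is a space over $\lambda+1$ which resolves every uncountable regular
cardinal below $\lambda$. If $\lambda$ is not itself such a cardinal, then
Spine Theorem II gives a spine over $\lambda+1$. If it is, apply Spine Theorem
II to the part of $S$ over $[0,\lambda)$ to get a spine over $\lambda$. The
Coloring Lemma, applied in $V$, and Spine Theorem I then give a spine over
$\lambda+1$.
\end{proof}

A spine $X$ over $\kappa+1$ has points $G_\delta$ and size at least $\kappa$,
and by the Tameness Lemma both $X$ and $X^\omega$ are Lindel\"of. This proves
the Main Theorem except for its last clause. It also answers the problem with
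which we began.

\begin{named}{Corollary}
In $L[c]$, every infinite cardinal with no Mahlo cardinal at or below it is the
size of a zero-dimensional Hausdorff Lindel\"of space with points $G_\delta$.
If ZFC is consistent, then it is consistent with ZFC and GCH that there are
such spaces of every infinite cardinality.
\end{named}

\begin{proof}
GCH holds in $L$ and in $L[c]$, so weakly Mahlo cardinals are Mahlo. By
induction, the spine we built over an infinite $\lambda+1$ has at most
$|\lambda|^{\aleph_0}$ points. Indeed, the tree $T$ in Spine Theorem I has size
$\lambda$, and each fresh member of $Y_T$ is the union of countably many
members of $T$. The other operations are countable products and unions of at
most $|\lambda|^{\aleph_0}$ pieces.

So when $\cf(\kappa)>\omega$, the spine over $\kappa+1$ has exactly $\kappa$
points. When $\cf(\kappa)=\omega$, take a disjoint sum of countably many
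smaller examples. For the last assertion, start with $L$, cut off at its least
inaccessible cardinal if it has one.
\end{proof}

The last clause of the Main Theorem uses Hamkins's lemma at full strength.
Following Tall \cite{T}, call a Lindel\"of space \emph{indestructible} if it
remains Lindel\"of after every countably closed forcing. (See \cite{LM} for
related preservation results.) Tall showed that after a supercompact cardinal
is L\'evy collapsed to $\omega_2$, indestructible Lindel\"of spaces with points
$G_\delta$ have size at most $\aleph_1$. Granted the consistency of a
supercompact cardinal, the next theorem therefore shows that for indestructible
spaces the existence of a bound is independent of ZFC.

\begin{named}{Indestructibility Theorem}
The spines built in Spine Theorem III, and their countable powers, are
indestructible in $V[c]$.
\end{named}

\begin{proof}
Let $W$ be a countably closed forcing extension of $V[c]$. It has no new
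$\omega$-sequences of elements of $V[c]$. We check that our proofs of tameness
apply in $W$ to the same sets and maps.

The two-step forcing from $V$ to $W$ is proper. By density, every element of
$H_\chi^W$ therefore lies in the generic extension $N$ of some countable
$N_0\prec H_\chi^V$ from $V$ with $N\cap V=N_0$. So $W$ has enough suitable
models. The claim in the Key Lemma concerns only reals, so it holds in $W$.
Hence the Key Lemma and the Tameness Lemma hold in $W$.

The ordinals of countable cofinality are unchanged, and countable products of
old spaces have no new points. The only other place where we needed a limit
point to belong to a space was the Tree Lemma, which used that $Y_T$ contains
every fresh sequence whose proper initial segments lie in $T$. Suppose that
$b\in W$ is such a sequence. Its graph codes a fresh subset of the ordinal
$\omega\cdot|b|$. By Hamkins's Key Lemma \cite{H}, with $\beta=\omega$, the
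length of $b$ has cofinality $\omega$. Thus $b$ is the union of an
$\omega$-sequence of members of $T$, so it lies in $V[c]$ and is already in
$Y_T$.

Following the construction step by step, we conclude that every space shown
above to be tame in $V[c]$ is tame in $W$. In particular, the spine over
$\lambda+1$ and its countable power are Lindel\"of in $W$.
\end{proof}

Two questions are left open here. Our induction stops at the least weakly Mahlo
cardinal, so it does not show that examples can be found all the way up to an
existing measurable cardinal. A weakly compact cardinal seems to be the real
test. It carries no coloring of the kind we used, and by Shelah \cite{S} it is
never the exact size of a Lindel\"of space with points $G_\delta$.

\begin{named}{Question}
Can a regular Lindel\"of space with points $G_\delta$ be larger than a weakly
compact cardinal?
\end{named}

The second question is the part of Arhangel'skii's problem which a consistent
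example cannot decide.

\begin{named}{Question}
Does ZFC alone prove that there is a regular Lindel\"of space with points
$G_\delta$ which is larger than the continuum?
\end{named}

\end{document}
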